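\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deftn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}

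\begin{document}

\title[Arithmetic classes of K3 bundles]{Arithmetic characteristic classes of K3 bundles and Nielsen realization up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the K3 manifold and $\Ga$ the arithmetic group through which $\Diff(K)$ acts on cohomology. We prove that the rational cohomology of $\Ga$ injects into that of $B\Diff(K)$ in every degree, and that the generalized Miller--Morita--Mumford class $\kappa_{\cL_{i+1}}$ is nonzero exactly when $i\le 9$. For an arbitrary subgroup of $\Ga$, we show that a rational homology class comes from smooth $K$-bundles if and only if it comes from families of Einstein metrics. As an application, no finite-index subgroup of the mapping class group of $K$ can be realized by $C^1$-diffeomorphisms, or even up to coherent homotopy.
\end{abstract}

\maketitle

\section{Introduction}

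Let $K$ be the smooth oriented $4$-manifold underlying a complex K3 surface. We write $\Diff(K)$ for its group of smooth diffeomorphisms and $\Mod(K)=\pi_0\Diff(K)$. Evaluating a class $c\in H^j(B\SO(4);\Q)$ on the vertical tangent bundle of the universal $K$-bundle and integrating over the fibers gives the \emph{generalized Miller--Morita--Mumford class} $\kappa_c\in H^{j-4}(B\Diff(K);\Q)$. For the Hirzebruch polynomials $\cL_j$, Giansiracusa, Kupers and Tshishiku \cite{GKT} proved that $\kappa_{\cL_2}\neq0$, and more generally that $\kappa_{\cL_{i+1}}\ne0$ for $i\le 8$. We determine the exact range.

\begin{mainthm}\label{thm:range}
The class $\kappa_{\cL_{i+1}}\in H^{4i}(B\Diff(K);\Q)$ is nonzero if and only if $i\le 9$. These classes generate a subring isomorphic to $\Q[\ell]/(\ell^{10})$, with $\ell$ of degree $4$.
\end{mainthm}

The vanishing is elementary. The new class, in degree $36$, cannot be detected on the moduli spaces of quasi-polarized K3 surfaces used in \cite{GKT}. There it is a multiple of the eighteenth power of the Hodge class, which is zero \cite{vdGK,Petersen}.

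Let $\La=H^2(K;\Z)$, let $\Ga<\OO(\La)$ be the image of $\Diff(K)$, and let $\alpha\colon B\Diff(K)\to B\Ga$ be the induced map. The classes in Theorem \ref{thm:range} are pulled back along $\alpha$. Using Einstein metrics, as in \cite{Giansiracusa}, it is shown in \cite[\S5]{GKT} that $\alpha^*$ is injective in degree $4$. We remove the restriction on the degree.

\begin{mainthm}\label{thm:inject}
The ring homomorphism $\alpha^*\colon H^*(B\Ga;\Q)\to H^*(B\Diff(K);\Q)$ is split injective.
\end{mainthm}

The analogous statement for finite-index subgroups of $\Ga$ turns out to be false, and we can say exactly how it fails. Let $\Delta\subset\La$ be the set of \emph{roots}, the vectors of square $-2$, and let $\Q\Delta$ be the permutation module. Each root defines a wall of codimension $3$ in the symmetric space of $\Ga$. Together the walls define a class $\tau\in H^3(B\Ga;\Q\Delta)$ (Definition \ref{def:tau}). Let $\cM$ be the homotopy moduli space of Einstein metrics on $K$. For a subgroup $G\le\Ga$, write $\cM_G$ and $B\Diff(K)_G$ for the covering spaces corresponding to $G$.

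\begin{mainthm}\label{thm:monodromy}
Let $B$ be a closed connected oriented manifold and $\rho\colon\pi_1(B)\to\Ga$ a homomorphism. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\rho^*\tau=0\in H^3(B;\Q\Delta)$;
\item after pulling back along some map $B'\to B$ of nonzero degree, $\rho$ is the monodromy of a smooth $K$-bundle;
\item after pulling back along some map $B'\to B$ of nonzero degree, $\rho$ is the monodromy of a smooth $K$-bundle with a fiberwise Einstein metric.
\end{enumerate}
Moreover, for every subgroup $G\le\Ga$, the groups $H_*(B\Diff(K)_G;\Q)$ and $H_*(\cM_G;\Q)$ have the same image in $H_*(BG;\Q)$.
\end{mainthm}

In \cite{GKT} the non-vanishing results are combined with Bott's vanishing theorem to show that no finite-index subgroup of $\Mod(K)$ lifts to a group of $C^2$-diffeomorphisms. The class $\tau$ gives an obstruction that needs less regularity and a much smaller group.

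\begin{mainthm}\label{thm:nielsen}
There is a subgroup $\Pi\cong\Z^3$ of $\Ga$ such that no finite-index subgroup of $\Pi$ is the monodromy group of a smooth $K$-bundle over the $3$-torus. Consequently, if $H\le\Mod(K)$ has finite index, then no map $BH\to B\Diff(K)$ induces the inclusion on fundamental groups, and $H$ does not lift to the group of $C^1$-diffeomorphisms of $K$.
\end{mainthm}

Subgroups of order two that cannot be realized were found by Baraglia--Konno \cite{BKnote} and Farb--Looijenga \cite{FL}. Lin--Sha \cite{LS} recently showed that the subgroup generated by a Dehn twist cannot be realized up to coherent homotopy. These obstructions disappear in torsion-free subgroups of finite index.

Two earlier works are close to Theorems \ref{thm:monodromy} and \ref{thm:nielsen}. Baraglia \cite{Baraglia} used the families Seiberg--Witten invariants attached to roots to detect an infinite-rank summand of $\pi_1\Diff(K)$, and we use the same invariants at the level of cochains. Tshishiku \cite{Tshishiku}, following Millson--Raghunathan \cite{MR}, paired walls with flat tori to produce classes in degree three for finite-index subgroups of $\Ga$, and studied whether they come from $K$-bundles. Our torus is an explicit instance of that construction.

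We do not determine the ring generated by \emph{all} the classes $\kappa_c$; see Remark \ref{rmk:taut}. Our methods also say nothing about realization by homeomorphisms.

\section{Einstein metrics and reflections}\label{sec:einstein}

In this section we prove Theorem \ref{thm:inject}. The lattice $\La$ has signature $(3,19)$. Let $X$ be the space of positive definite $3$-planes in $\La_\R=\La\otimes\R$, a contractible manifold of dimension $57$. It carries the tautological bundle $H^+$ and its orthogonal complement $H^-$. Fix an orientation of $H^+$. By \cite{Matumoto,Donaldson}, $\Ga$ is the subgroup of $\OO(\La)$ preserving this orientation. We use the homotopy quotient $X\sslash\Ga$ as our model for $B\Ga$.

For $\delta\in\Delta$, let $\sigma_\delta$ be the section of $H^+$ whose value at $x$ is the orthogonal projection of $\delta$ to $x$. Its zero set is the \emph{wall} $D_\delta$. In the Euclidean norm on $\La_\R$ determined by $x$, the root $\delta$ has squared length $2+2|\sigma_\delta(x)|^2$. Hence:
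\begin{equation}\label{eqn:finite}
\text{for $C\subset X$ compact and $R\ge 0$, only finitely many $\delta\in\Delta$ have $\min\nolimits_C|\sigma_\delta|\le R$.}
\end{equation}
In particular the walls are locally finite. More generally, for a negative definite subspace $S\subset\La_\R$ we set $D_S=\{x\in X\mid x\perp S\}$. This is a nonempty submanifold with normal bundle $\Hom(H^+,S)$. Put
\[\cT=X\setminus\bigcup_{\delta\in\Delta}D_\delta\qquad\text{and}\qquad\cM=\cT\sslash\Ga.\]

We use the global Torelli theorem in the form given in \cite[\S2]{BKnote}, following \cite[\S4]{Giansiracusa}. It identifies $\cM$ with the homotopy quotient by $\Diff(K)$ of the space of unit volume Einstein metrics on $K$, in such a way that the projection $\cM\to B\Ga$ factors as
\[\cM\overset{\iota}{\longrightarrow}B\Diff(K)\overset{\alpha}{\longrightarrow}B\Ga.\]
Since the walls have codimension $3$, the space $\cT$ is simply connected. So $\iota$ induces a section $\Ga\to\Mod(K)$ \cite[Theorem 1.1]{BKnote}.

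\begin{prop}\label{prop:einstein}
The map $\cM\to B\Ga$ induces an isomorphism on rational cohomology.
\end{prop}

\begin{proof}
For $x\in X$, let $S_x\subset x^\perp$ be the real span of the roots orthogonal to $x$. If $x'$ is close to $x$, then $S_{x'}\subset S_x$, with equality exactly when $x'\in D_{S_x}$. The sets $X_r=\{x\mid\dim S_x\le r\}$ are therefore open and $\Ga$-invariant, with $X_0=\cT$ and $X_{19}=X$. Moreover $X_r\setminus X_{r-1}$ is a closed submanifold of $X_r$. It is the disjoint union of the sets $Z_S=\{x\mid S_x=S\}$ with $\dim S=r$, and $Z_S$ is open in $D_S$. The Thom isomorphism gives
\[H^*_\Ga(X_r,X_{r-1};\Q)\cong\prod_{S}H^{*-3r}_{\Ga_S}(Z_S;\mathfrak o).\]
Here $S$ runs over orbit representatives, $\Ga_S$ is the stabilizer of $S$, and $\mathfrak o$ is the rational orientation system of $\Hom(H^+,S)$. It suffices to show that each factor vanishes when $r\ge1$.

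The reflection $s_\delta(v)=v+\langle v,\delta\rangle\delta$ in a root $\delta\in S$ acts as the identity on every plane $x\in D_S$, so it lies in $\Ga$. These reflections generate a finite normal subgroup $W_S$ of $\Ga_S$, which acts trivially on $Z_S$. Each of them acts on the fibers of $\Hom(H^+,S)$ with determinant $(-1)^3=-1$, hence on $H^t(Z_S;\mathfrak o)$ by $-1$. Thus $H^*(W_S;H^t(Z_S;\mathfrak o))=0$. The Hochschild--Serre spectral sequence gives $H^*(\Ga_S;H^t(Z_S;\mathfrak o))=0$ for all $t$, and so $H^*_{\Ga_S}(Z_S;\mathfrak o)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inject}]
By Proposition \ref{prop:einstein}, $\iota^*\circ\alpha^*$ is a ring isomorphism.
\end{proof}

\begin{rmk}
The local model for this argument is the familiar fact that unordered configuration spaces of $\R^3$ are rationally acyclic. It needs the reflections, which the subgroup $\Ga_{\mathrm{Ein}}$ used in \cite{GKT} does not contain. The moduli space that includes orbifold metrics has the rational cohomology of the arithmetic group \cite{Degen}. Proposition \ref{prop:einstein} shows that removing the singular metrics does not change this.
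\end{rmk}

\section{Miller--Morita--Mumford classes and the ninth power}\label{sec:mmm}

Let $\ell=p_1(H^+)\in H^4(B\Ga;\Q)$. We first express the classes $\kappa_{\cL_{i+1}}$ in terms of $\ell$, as in \cite[\S3]{GKT}.

\begin{lem}\label{lem:signature}
We have $\ell^{10}=0$, and $\kappa_{\cL_{i+1}}=\frac{4^{i+1}}{(2i)!}\,\alpha^*\ell^i$ for $i\ge1$.
\end{lem}

\begin{proof}
The bundle $H^+\oplus H^-$ over $B\Ga$ is flat, so its rational Pontryagin classes vanish. Hence $p(H^-)=(1+\ell)^{-1}$. As $H^-$ has rank $19$, we get $\ell^{10}=p_{10}(H^-)=0$.

The signature theorem for families \cite[\S4]{Atiyah} says that
\[\alpha^*\big(\ch(H^+\otimes\C)-\ch(H^-\otimes\C)\big)=\int_\pi\prod_{j=1}^2\frac{x_j}{\tanh(x_j/2)},\]
where the $x_j^2$ are the Pontryagin roots of the vertical tangent bundle. By flatness, the left side is $\alpha^*(4\cosh\sqrt\ell-20)$. The part of the right side in degree $4i$ is $4^{-i}\kappa_{\cL_{i+1}}$.
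\end{proof}

The next result can be extracted from Franke's description of the kernel of the Matsushima homomorphism \cite{Franke}, recalled in \cite[\S4]{GKT}. We give a direct proof in the same spirit, which does not use automorphic forms.

\begin{prop}\label{prop:ninth}
The class $\ell^9\in H^{36}(B\Ga;\Q)$ is nonzero.
\end{prop}

\begin{proof}
Give $H^+$ the connection obtained by orthogonal projection from $X\times\La_\R$, and let $\phi$ be its first Pontryagin form. This $4$-form on $X$ is invariant under $\OO(3,19)$. The planes containing a fixed positive line form the Hermitian symmetric space of $\SO_0(2,19)$, of complex dimension $19$. On it, $\phi$ restricts to the square of a nonzero multiple of the K\"ahler form. Thus $\phi^9\ne0$.

Orient $X$ and let $\psi=*\phi^9$. This $21$-form is invariant under $\SO_0(3,19)$, hence closed, and $\phi^9\wedge\psi$ is a positive multiple of the volume form.

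\emph{Step 1: some restrictions of $\psi$ vanish.} Take an orthogonal decomposition
\[\La_\R=\R^{k,k}\oplus\R^{3-k,19-k},\qquad k\in\{1,2,3\},\]
and let $X^{(k)}\subset X$ consist of the planes that are sums of a subspace of each summand. We claim that $\psi$ restricts to zero on $X^{(k)}$.

For $x\in X^{(k)}$, choose orthonormal bases of $x$ and $x^\perp$ adapted to the decomposition. They give coordinates $a_{ij}$ on $T_xX=\Hom(x,x^\perp)$, with $1\le i\le3$ and $1\le j\le19$. Reflection in the $j$th basis vector of $x^\perp$ negates $a_{1j},a_{2j},a_{3j}$ and fixes the other coordinates. It preserves $\phi$ and reverses the orientation of $X$, so it negates $\psi$. Therefore each monomial of $\psi_x$ contains, for every $j$, an odd number of the three coordinates $a_{1j},a_{2j},a_{3j}$.

If $k=3$, all three coordinates vanish on $T_xX^{(k)}$ for some $j$. If $k=1$ or $2$, at least one of them vanishes for every $j$, so a monomial with nonzero restriction would have degree exactly $19$. Since $\psi$ has degree $21$, the claim follows.

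\emph{Step 2: behavior at infinity.} Let $\overline X$ be the Borel--Serre bordification \cite{BS}. It is covered by the corners attached to minimal rational parabolic subgroups. As $\La$ contains three orthogonal hyperbolic planes, these subgroups are also minimal over $\R$. Fix one of them and a base point $o\in X$. The Iwasawa decomposition identifies $X$ with $NA$ through $na\mapsto na\cdot o$. If $\beta_1,\beta_2,\beta_3$ are the simple restricted roots and $t_k=a^{-\beta_k}$, then the corner is $N\times[0,\infty)^3$ with coordinates $(n,t_1,t_2,t_3)$.

The left-invariant $1$-forms on $NA$ have a basis consisting of the forms $dt_k/t_k$ and the forms
\begin{equation}\label{eqn:coframe}
t_1^{m_1}t_2^{m_2}t_3^{m_3}\,\theta.
\end{equation}
Here $\theta$ runs over the left-invariant forms on $N$ dual to a basis of root vectors, and $\sum m_k\beta_k$, with $m_k\ge0$, is the corresponding restricted root.

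Trivialize $H^+$ by translating a frame at $o$ by $NA$. The connection form is then the $\mathfrak{so}(3)$-component of the Maurer--Cartan form of $NA$. The Lie algebra of $A$ has no such component, so only the forms \eqref{eqn:coframe} occur. Thus $\phi$ extends smoothly over the corner.

The form $\psi$ is a linear combination, with constant coefficients, of monomials in our basis. Fix $k$. The monomials with no factor \eqref{eqn:coframe} having $m_k>0$ make up the restriction of $\psi$ to the orbit of $o$ under the Levi subgroup $\GL_k(\R)\times\SO(3-k,19-k)$. This orbit lies in some $X^{(k)}$, so by Step 1 there are no such monomials. Hence, for each $k$, every monomial of $\psi$ carries a positive power of $t_k$, which cancels the possible pole of $dt_k/t_k$. It follows that $\psi$ extends smoothly over the corner. Each monomial is then divisible by $t_k$ or by $dt_k$, so $\psi$ pulls back to zero on the face $t_k=0$.

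\emph{Step 3: Stokes' theorem.} Choose a neat finite-index subgroup $\Ga'\le\Ga\cap\SO_0(3,19)$. Then $\overline Y=\Ga'\backslash\overline X$ is a compact oriented manifold with corners, homotopy equivalent to its interior $\Ga'\backslash X$. By Step 2, $\phi$ and $\psi$ are smooth closed forms on $\overline Y$, and $\phi$ represents the pullback of $\ell$. If $\ell^9$ were zero, we could write $\phi^9=d\xi$ with $\xi$ smooth on $\overline Y$. This would give the contradiction
\[0<\int_{\overline Y}\phi^9\wedge\psi=\int_{\partial\overline Y}\xi\wedge\psi=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
The class $\kappa_{\cL_1}$ is the signature $-16$. For $i\ge1$, combine Lemma \ref{lem:signature}, Proposition \ref{prop:ninth} and Theorem \ref{thm:inject}.
\end{proof}

\begin{rmk}\label{rmk:taut}
Einstein families detect no further classes $\kappa_c$. Self-dual harmonic forms of an Einstein metric on $K$ are parallel, so over $\cM$ the bundle of vertical self-dual $2$-forms is pulled back from $H^+$. This gives $p_1+2e=\ell$ on the total space. After substituting $p_1=\ell-2e$, the coefficient of $e^j$ in $\cL_j$ is, up to sign, the coefficient of $x^{2j}$ in $x^2\coth^2x$, which is nonzero. By Lemma \ref{lem:signature} and induction on $j$, all the $\kappa_{e^j}$, and hence all the $\kappa_c$, restrict to polynomials in $\ell$. So the ring generated by the $\kappa_c$ is the direct sum of $\Q[\ell]/(\ell^{10})$ and the ideal of its elements that vanish on $\cM$. We do not know whether this ideal is zero.
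\end{rmk}

\section{The wall class}\label{sec:wall}

We now define $\tau$ and show that it is the only rational obstruction to lifting from $B\Ga$ to $\cM$. Homology has rational coefficients throughout this section.

The oriented bundle $H^+$ is trivial over $X$, so $\sigma_\delta$ defines a map $X\setminus D_\delta\to\R^3\setminus\{0\}$. Let $\omega_\delta\in H^2(X\setminus D_\delta;\Q)$ be the pullback of the generator. Consider
\[\omega\colon H_2(\cT)\longrightarrow\Q\Delta,\qquad z\longmapsto\sum_{\delta\in\Delta}\omega_\delta(z)\,[\delta].\]
The sum is finite because $z$ bounds in a compact subset of $X$. The map is $\Ga$-equivariant because $\Ga$ preserves the orientation of $H^+$. We regard $\omega$ as an invariant element of $H^2(\cT;\Q\Delta)$.

\begin{deftn}\label{def:tau}
The \emph{wall class} $\tau\in H^3(B\Ga;\Q\Delta)$ is the transgression of $\omega$ in the fibration $\cT\to\cM\to B\Ga$.
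\end{deftn}

We will use the following concrete description. Let $B$ be a closed triangulated manifold with a homomorphism $\rho\colon\pi_1(B)\to\Ga$, and let $f\colon\widetilde B\to X$ be a $\rho$-equivariant map. If $f$ sends the $2$-skeleton into $\cT$, then $\rho^*\tau$ is represented by the cocycle $s\mapsto\omega(f_*\partial s)$. Form the covering space $B^\Delta=\widetilde B\times_{\pi_1(B)}\Delta$ of $B$, so that
\[H^3(B;\Q\Delta)=H^3_c(B^\Delta;\Q).\]
The sections $\sigma_\delta\circ f$ assemble to a section $\sigma$ of $H^+$ over $B^\Delta$, and $|\sigma|$ is proper by \eqref{eqn:finite}. The cocycle above assigns to a $3$-simplex of $B^\Delta$ the degree of $\sigma$ on its boundary. In other words, \emph{$\rho^*\tau$ is the compactly supported Euler class of $H^+$ defined by $\sigma$.} In this form the description holds for any $f$. The class does not change if we add a bounded section to $\sigma$, since the zeros of the linear homotopy stay in a compact set.

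The next lemma adapts the deletion--restriction argument and the Brieskorn decomposition for hyperplane arrangements \cite{OT}; compare \cite[\S5]{Giansiracusa}.

\begin{lem}\label{lem:homology}
The homology of $\cT$ vanishes in odd degrees. For each $k$, the map
\[\omega^k\colon H_{2k}(\cT)\longrightarrow(\Q\Delta)^{\otimes k},\qquad z\longmapsto\sum(\omega_{\delta_1}\cdots\omega_{\delta_k})(z)\,[\delta_1]\otimes\cdots\otimes[\delta_k],\]
has a $\Ga$-equivariant left inverse.
\end{lem}

\begin{proof}
Fix $o\in X$. Taking graphs identifies $X$ with the convex open set of $u\in\Hom(o,o^\perp)$ of operator norm less than $1$, and it trivializes $H^+$. Viewed as a section of the dual bundle, $\sigma_\delta$ becomes the affine map $X\to o^*\cong\R^3$ given by $\sigma_\delta(u)(v)=\langle\delta,v+uv\rangle$. In particular each $D_S$ is the intersection of $X$ with an affine subspace.

\emph{Step 1: injectivity.} Let $S$ be negative definite (possibly zero), let $C$ be a convex open subset of $D_S$, and let $\delta_1,\ldots,\delta_n$ be roots not in $S$. We claim that the cohomology ring of $U=C\setminus\bigcup_iD_{\delta_i}$ is generated by the $\omega_{\delta_i}$.

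We use induction on $n$, the case $n=0$ being clear. If $C'=C\cap D_{\delta_n}$ is empty or lies in an earlier wall, we may omit $\delta_n$. Otherwise $S'=S+\R\delta_n$ is negative definite and contains none of the earlier roots, and $C'$ is a convex open subset of $D_{S'}$. Let $U'$ and $U''$ be the complements of the first $n-1$ walls in $C$ and $C'$. The Gysin sequence
\[H^j(U')\longrightarrow H^j(U)\overset{\mathrm{res}}{\longrightarrow}H^{j-2}(U'')\]
is exact, and $\mathrm{res}(\omega_{\delta_n}a)=\pm a|_{U''}$ for $a\in H^{j-2}(U')$. The claim follows from the induction hypothesis for $U'$ and $U''$.

Now $H_*(\cT)$ is the colimit of the groups $H_*(C\cap\cT)$, where $C$ runs over relatively compact convex open subsets of $X$. Each such $C$ meets finitely many walls. Hence the odd homology vanishes and $\omega^k$ is injective.

\emph{Step 2: vanishing products.} Suppose that $\delta_1,\ldots,\delta_k$ are not a basis of a negative definite subspace. The image of the affine map $(\sigma_{\delta_1},\ldots,\sigma_{\delta_k})\colon X\to(\R^3)^k$ is convex. If it contains $0$, the $\delta_i$ span a negative definite subspace, so they are dependent and the image lies in a proper linear subspace. In either case $0$ is not an interior point, so there is a nonzero $(v_1,\ldots,v_k)$ with $\sum v_i\cdot\sigma_{\delta_i}\ge0$ on $X$.

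The normalized map $\cT\to(S^2)^k$ then misses any point whose $i$th coordinate is $-v_i/|v_i|$ whenever $v_i\ne0$. As $\omega_{\delta_1}\cdots\omega_{\delta_k}$ is the pullback of the top class of $(S^2)^k$, it is zero.

\emph{Step 3: the splitting.} For a negative definite $k$-dimensional subspace $S$ spanned by roots, let $V_S\subset(\Q\Delta)^{\otimes k}$ be spanned by the tensors $[\delta_1]\otimes\cdots\otimes[\delta_k]$ for which the $\delta_i$ form a basis of $S$. It is finite-dimensional. By Step 2, the image $I$ of $\omega^k$ lies in $\bigoplus_SV_S$. We claim that $I=\bigoplus_S(I\cap V_S)$.

Choose $x\in D_S$ with $S_x=S$, and a convex neighborhood $C$ of $x$ that meets only the walls of roots in $S$. Let $\cT_S$ be the complement of these walls in $X$. Radial contraction towards $x$ shows that $C\cap\cT\to\cT_S$ is a homology isomorphism. Given $z\in H_{2k}(\cT)$, pick $z_S\in H_{2k}(C\cap\cT)$ with the same image in $H_{2k}(\cT_S)$. Then $\omega^k(z_S)$ has the same $V_S$-component as $\omega^k(z)$. Its other components vanish, because $\omega_\delta$ is zero on $C$ for $\delta\notin S$. This proves the claim.

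Give $(\Q\Delta)^{\otimes k}$ the $\Ga$-invariant inner product in which the basis tensors are orthonormal. The $V_S$ are finite-dimensional and are spanned by disjoint sets of basis tensors. By the claim, the orthogonal projection onto $I$ therefore exists, and it is equivariant.
\end{proof}

\begin{prop}\label{prop:lift}
Let $B\to B\Ga$ be a map from a connected CW complex, and let $P\to B$ be the pullback of the fibration $\cM\to B\Ga$. If $\tau$ pulls back to zero on $B$, then $H_*(P;\Q)\to H_*(B;\Q)$ is surjective.
\end{prop}

\begin{proof}
This is a Leray--Hirsch argument with local coefficients. Since the transgression of $\omega$ vanishes, $\omega$ is the restriction of a class in $H^2(P;\Q\Delta)$. Take its $k$th cup power and apply the left inverse from Lemma \ref{lem:homology} to the coefficients. We obtain a class $c_k\in H^{2k}(P;H_{2k}(\cT))$ whose restriction to the fiber is the identity map of $H_{2k}(\cT)$.

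In the rational Serre spectral sequence of $P\to B$, the odd rows vanish and
\[E_2^{s,2k}=H^s\big(B;\Hom(H_{2k}(\cT),\Q)\big).\]
Every element of this group is represented by the product of $c_k$ with a class pulled back from $B$, using the evaluation pairing on coefficients. So all differentials vanish, and $H^*(B;\Q)\to H^*(P;\Q)$ is injective. The statement follows by duality.
\end{proof}

\section{Monodromy of smooth bundles}\label{sec:sw}

To compare smooth bundles with Einstein families, we use the Seiberg--Witten equations for families \cite{LL}; see also \cite[\S2]{Baraglia}. Counting solutions cell by cell to obtain a cochain is an idea we take from \cite{Konno}.

For a root $\delta$, let $\mathfrak s_\delta$ be the spin$^c$ structure on $K$ with $c_1=2\delta$. Its Dirac operator has complex index $(-8+16)/8=1$, so the Seiberg--Witten moduli space has expected dimension $2-1-3=-2$. Given a metric and a self-dual perturbation $\eta$ with harmonic part $[\eta]$, reducible solutions exist exactly when $\sigma_\delta-[\eta]/4\pi\in H^+$ is zero. The orientation of $H^+$ orients the moduli spaces.

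We need the following case of the wall-crossing formula \cite{LL,BKfamilies}. Consider a smooth $K$-bundle over $S^2$, with a generic family of metrics and perturbations having no reducible solutions for $\mathfrak s_\delta$. Then the signed count of solutions depends only on the degree $d$ of the nowhere zero section $\sigma_\delta-[\eta]/4\pi$ of the trivial bundle $H^+$. Increasing $d$ by one changes the count by a universal sign $\epsilon$. For the product bundle, a generic constant metric and perturbation have $d=0$ and no solutions. So
\begin{equation}\label{eqn:wallcrossing}
\text{for the product bundle over $S^2$, the signed count of solutions is $\epsilon d$.}
\end{equation}

\begin{prop}\label{prop:sw}
If $\rho$ is the monodromy of a smooth $K$-bundle over a closed manifold $B$, then $\rho^*\tau=0$.
\end{prop}

\begin{proof}
Choose a smooth triangulation of $B$ and a fiberwise metric, and let $f\colon\widetilde B\to X$ be the period map. Choose a family $\eta$ of perturbations. Each point of $B^\Delta$ determines a fiber with a metric, a perturbation and a spin$^c$ structure $\mathfrak s_\delta$, so we have a parametrized moduli space over $B^\Delta$. Its reducible points lie over the zeros of $\sigma^\eta=\sigma-[\eta]/4\pi$.

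The a priori bound on the self-dual curvature of a solution is uniform over $B$ and independent of the spin$^c$ structure. It bounds $|\sigma|$ at every point of $B^\Delta$ over which there is a solution. By \eqref{eqn:finite}, these points lie in a compact subset of $B^\Delta$.

Take $\eta$ generic with respect to each of the countably many simplices of $B^\Delta$. Then there are no solutions over the $1$-skeleton and no reducible solutions over the $2$-skeleton. Over each $2$-simplex there are finitely many solutions, all regular. The monodromy preserves the orientation of $H^+$, so their signed counts define a simplicial $2$-cochain $c$ on $B^\Delta$. It has compact support.

Let $s$ be a $3$-simplex of $B^\Delta$. The bundle is trivial over $s$. We may round the edges of $\partial s$, since there are no solutions near the $1$-skeleton. Then \eqref{eqn:wallcrossing} gives
\[c(\partial s)=\epsilon\deg(\sigma^\eta|_{\partial s}).\]
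Thus the compactly supported Euler class defined by $\sigma^\eta$ is represented by the coboundary of $\epsilon c$. Since $\sigma^\eta-\sigma$ is bounded, this class is $\rho^*\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
Clearly (iii) implies (ii). By Poincar\'e duality, a map $B'\to B$ of nonzero degree is injective on cohomology with coefficients in any local system of rational vector spaces. So (ii) implies (i) by Proposition \ref{prop:sw}.

Assume (i). By Proposition \ref{prop:lift}, the fundamental class of $B$ lifts to the rational homology of $P$. By Thom's theorem, a nonzero multiple of the lift is represented by a map from a closed oriented manifold to $P$. Some component $B'$ of this manifold maps to $B$ with nonzero degree, and the composition $B'\to P\to\cM$ gives (iii).

For the last statement, $\cM_G\to BG$ factors through $B\Diff(K)_G$, which gives one inclusion. For the other, $H_*(B\Diff(K)_G;\Q)$ is spanned by the classes of maps $B\to B\Diff(K)_G$ from closed connected oriented manifolds. For such a map, Propositions \ref{prop:sw} and \ref{prop:lift} show that $[B]$ lifts to the rational homology of $P$. As $P$ is also the pullback of $\cM_G\to BG$, the image of $[B]$ in $H_*(BG;\Q)$ comes from $\cM_G$.
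\end{proof}

\section{Nielsen realization}\label{sec:nielsen}

It remains to find a torus on which $\tau$ does not vanish. Write $\La$ as the sum of three hyperbolic planes and two copies of $-E_8$. For $i=1,2,3$, choose $u_i$ of square $4$ in the $i$th hyperbolic plane. In one copy of $-E_8$, choose roots $\delta_0,w_1,w_2,w_3$ forming a $D_4$ diagram: the $w_i$ are mutually orthogonal and $\langle\delta_0,w_i\rangle=1$. The vector $w_i'=2u_i+3w_i$ is also a root. Set
\[g_i=s_{w_i'}s_{w_i}\in\Ga\qquad\text{and}\qquad\Pi=\langle g_1,g_2,g_3\rangle.\]

The planes $L_i=\R u_i+\R w_i$ are mutually orthogonal of signature $(1,1)$. The element $g_i$ is the identity on $L_i^\perp$ and a nontrivial hyperbolic rotation on $L_i$. Let $F\subset X$ consist of the sums of three positive lines, one in each $L_i$. We identify $F$ with $\R^3$ by letting the $i$th line be spanned by the unit vector
\[\tfrac12\cosh(t_i)\,u_i+\tfrac1{\sqrt2}\sinh(t_i)\,w_i.\]
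Then $\Pi\cong\Z^3$ acts on $F$ as a lattice of translations.

Let $\Ga(8)$ be the kernel of the action of $\Ga$ on $\La/8\La$, and let $O$ be the set of roots congruent to $\delta_0$ modulo $8\La$. Summing the coefficients of the elements of $O$ is a $\Ga(8)$-invariant map $\Q\Delta\to\Q$. It sends $\tau$ to a class $\tau_O\in H^3(B\Ga(8);\Q)$.

\begin{lem}\label{lem:torus}
For every finite-index subgroup $\Pi'\le\Pi\cap\Ga(8)$, the class $\tau_O$ is nonzero on the torus $F/\Pi'$.
\end{lem}

\begin{proof}
We show that the zeros of $\sigma_\delta|_F$, for $\delta\in O$, are all nondegenerate and have the same sign. This suffices: the value of $\tau_O$ is the signed count of these zeros modulo $\Pi'$, and $\sigma_{\delta_0}$ vanishes at $t=0$.

For $\delta\in O$, put $a_i=\langle\delta,u_i\rangle$ and $b_i=\langle\delta,w_i\rangle$. Then $a_i\equiv0$ and $b_i\equiv1$ modulo $8$. The $i$th component of $\sigma_\delta|_F$ is
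\begin{equation}\label{eqn:component}
\tfrac12a_i\cosh t_i+\tfrac1{\sqrt2}\,b_i\sinh t_i.
\end{equation}
Suppose that $\sigma_\delta$ has a zero on $F$. Then the projections of $\delta$ to $L_1$, $L_2$, $L_3$ and to their common orthogonal complement all have nonpositive square, and these squares sum to $-2$. The projection to $L_i$ has square $a_i^2/4-b_i^2/2$, so $0\le2b_i^2-a_i^2\le8$. Since $2b_i^2-a_i^2\equiv2$ modulo $32$, we conclude that $2b_i^2-a_i^2=2$.

Thus $b_i+(a_i/2)\sqrt2$ is a unit of norm one in $\Z[\sqrt2]$, congruent to $1$ modulo $4$. The units of norm one are $\pm(3+2\sqrt2)^n$. Modulo $4$ we have $(3+2\sqrt2)^2\equiv1$, while neither $-1$ nor $-(3+2\sqrt2)$ is congruent to $1$. So the sign is positive, and $b_i>0$. At the zero, the derivative of \eqref{eqn:component} with respect to $t_i$ is
\[\frac{(2b_i^2-a_i^2)\cosh t_i}{2\sqrt2\,b_i}>0.\]
The Jacobian of $\sigma_\delta|_F$ is therefore diagonal with positive entries.
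\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nielsen}]
Suppose that a finite-index subgroup of $\Pi$ is the monodromy group of a smooth $K$-bundle over the $3$-torus. A surjection from $\Z^3$ onto this subgroup is an isomorphism. After passing to a finite cover, we may therefore assume that the base is $F/\Pi'$ with $\Pi'\le\Pi\cap\Ga(8)$, and that the monodromy is the inclusion of $\Pi'$. Proposition \ref{prop:sw} says that $\tau$ vanishes on this torus, contradicting Lemma \ref{lem:torus}.

Now let $H\le\Mod(K)$ have finite index, and let $s\colon\Ga\to\Mod(K)$ be the section from Section \ref{sec:einstein}. Then $\Pi'=\Pi\cap s^{-1}(H)$ has finite index in $\Pi$. A map $BH\to B\Diff(K)$ inducing the inclusion would give a smooth $K$-bundle over the torus $B\Pi'$ with monodromy group $\Pi'$, which we have just excluded. Finally, the inclusion of $\Diff(K)$ into the group of $C^1$-diffeomorphisms is a weak homotopy equivalence. So a lift of $H$ to the latter group would produce such a map.
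\end{proof}

\begin{rmk}
The same argument shows that for no $n\ge1$ are $g_1^n,g_2^n,g_3^n$ induced by commuting $C^1$-diffeomorphisms. For the statement about bundles, three is the smallest possible rank: since $\cT$ is simply connected, every map from a $2$-complex to $B\Ga$ lifts to $\cM$.
\end{rmk}

\begin{rmk}
The class $\tau_O$ is nonzero by Lemma \ref{lem:torus}. By Proposition \ref{prop:sw}, it vanishes on every closed oriented $3$-manifold mapping to $B\Diff(K)_{\Ga(8)}$. Hence
\[H^3(B\Ga(8);\Q)\longrightarrow H^3(B\Diff(K)_{\Ga(8)};\Q)\]
is not injective, and Theorem \ref{thm:inject} does not extend to finite-index subgroups.
\end{rmk}

\end{document}
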